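\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{quest}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Convexity, noise, and concentration in the classical positions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every norm on $\R^n$ which is in the $\ell$-position, or in the position of minimal $M$, satisfies
\[
\Pp\big(\big|\|G\|-\E\|G\|\big|>\varepsilon\,\E\|G\|\big)\le Ce^{-c\max\{\varepsilon^2,\varepsilon\}\log n},
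\qquad
\Pp\big(\|G\|\le\delta\,\E\|G\|\big)\le e^{-cn^{1-C\delta^2}}
\]
for $\varepsilon>0$ and $0<\delta\le 1/2$, where $G$ is a standard Gaussian vector. The first estimate answers a question of Paouris and Valettas and proves a conjecture of Tikhomirov on the randomized Dvoretzky theorem. The second replaces the exponent $1/4-C\delta^2$ of Paouris, Tikhomirov and Valettas by the optimal one. Both follow from a dimension-free, coordinate-free substitute for Talagrand's $L_1-L_2$ bound, valid for convex functions.
\end{abstract}

\section{Introduction}

Let $X=(\R^n,\|\cdot\|)$, $n\ge2$, be a normed space and let $G$ be a standard Gaussian vector in $\R^n$. Write $b$ for the Lipschitz constant of the norm with respect to the Euclidean metric, and $k=k(X)=(\E\|G\|/b)^2$ for the {\it critical dimension}. Gaussian concentration gives
\begin{equation}\label{eq:classical}
\max\Big\{\Pp\big(\|G\|\ge(1+t)\E\|G\|\big),\ \Pp\big(\|G\|\le(1-t)\E\|G\|\big)\Big\}\le e^{-t^2k/2},\quad t>0.
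\end{equation}
Since $k\ge c\log n$ in John's position\footnote{The letters $c,C,C_0,\dots$ denote positive universal constants. Those without a subscript may vary between occurrences.}, this leads to V.~Milman's randomized form of Dvoretzky's theorem \cite{Mil}. For small $t$, however, \eqref{eq:classical} misses the behavior of the cube, whose exponent is of order $t\log n$ and not $t^2\log n$ \cite{Sch}. Paouris and Valettas \cite[Theorem 1.5]{PV} proved that every norm has a linear image which does as well as the cube: for some $U\in GL(n)$,
\begin{equation}\label{eq:PV}
\Pp\big(\big|\|UG\|-\E\|UG\|\big|>t\,\E\|UG\|\big)\le C\exp(-c\max\{t^2,t\}\log n),\quad t>0.
\end{equation}
Their map $U$ is built from the Alon--Milman theorem and the Borsuk--Ulam theorem, and it makes essential use of only about $\sqrt n$ dimensions of the space. John's position cannot take its place \cite{Tik,PV}.

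Two other candidates are classical. The norm is in the {\it position of minimal $M$} if $\E\|G\|\le\E\|UG\|$ for all $U\in SL(n)$. It is in the {\it $\ell$-position} if $\E\|G\|^2\le \E\|UG\|^2$ for all $U\in SL(n)$. Every norm can be brought to either position by a linear map; see \cite{GM}. The following was asked in \cite{PV}.

\begin{quest}\label{q:main}
Does \eqref{eq:PV} hold with $U=I$ for every norm in the $\ell$-position, or in the position of minimal $M$?
\end{quest}

For $1$-unconditional norms the answer is known to be positive, by Tikhomirov \cite{Tik} in the $\ell$-position and by \cite[Proposition 2.5]{PV} in the position of minimal $M$. Tikhomirov conjectured that the resulting randomized Dvoretzky theorem holds in the $\ell$-position without unconditionality.

Below the mean the cube satisfies much stronger estimates than \eqref{eq:PV}, and these were studied by Paouris, Tikhomirov and Valettas \cite{PTV}; see also \cite{Mou} for recent work on Gaussian small ball probabilities. They obtained the estimates of the cube for $1$-unconditional norms in the two positions above. For a general norm they found linear maps $U,U'$ such that, for $0<\varepsilon,\delta<1/2$,
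\begin{equation}\label{eq:PTV}
\Pp\big(\|UG\|\le(1-\varepsilon)\E\|UG\|\big)\le 3e^{-n^{c\varepsilon}},\qquad
\Pp\big(\|U'G\|\le\delta\,\E\|U'G\|\big)\le 2e^{-cn^{1/4-C\delta^2}}.
\end{equation}
To our knowledge, \eqref{eq:PV} and \eqref{eq:PTV} are the best results available for arbitrary norms. We answer Question \ref{q:main} and obtain the estimates of the cube in all three regimes at once.

\begin{theorem}\label{thm:main}
Let $X=(\R^n,\|\cdot\|)$ be a normed space in the $\ell$-position or in the position of minimal $M$, and let $k=k(X)$.
\begin{itemize}
\item[\rm (i)] For all $t>0$,
\[
\Pp\big(\big|\|G\|-\E\|G\|\big|>t\,\E\|G\|\big)\le C\exp\Big(-c\max\Big\{t^2k,\ t\sqrt{k\log(en/k)}\Big\}\Big).
\]
Moreover $k\ge c\log n$, and \eqref{eq:PV} holds with $U=I$.
\item[\rm (ii)] For $0<\varepsilon\le1/2$ we have $\Pp\big(\|G\|\le(1-\varepsilon)\E\|G\|\big)\le C\exp(-cn^{c\varepsilon})$.
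\item[\rm (iii)] For $0<\delta\le1/2$ we have $\Pp\big(\|G\|\le\delta\,\E\|G\|\big)\le \exp(-cn^{1-C\delta^2})$.
\end{itemize}
\end{theorem}

Part (iii) is new even if one may choose the position freely. For $\delta\ge C/\sqrt{\log n}$, no position of $\ell_\infty^n$ satisfies a better bound, apart from the constants (Section \ref{sec:rem}).

Call a subspace {\it $(1+\varepsilon)$-spherical} if the maximum and the minimum of $\|\cdot\|$ on its Euclidean unit sphere have ratio at most $1+\varepsilon$. Part (i) yields Tikhomirov's conjecture.

\begin{corollary}\label{cor:dvo}
Let $X$ be as in Theorem \ref{thm:main}, let $0<\varepsilon\le1/2$ and let $m\le c\varepsilon\log n/\log(1/\varepsilon)$. A Haar distributed $m$-dimensional subspace is $(1+\varepsilon)$-spherical with probability at least $1-2n^{-c\varepsilon}$.
\end{corollary}

This range of $m$ is sharp for the cube \cite{Tik-cube}. The corollary concerns Haar distributed subspaces. If one asks only for the existence of a subspace, Klartag and Moshe \cite{KM} have recently shown that $n\ge (C/\varepsilon)^{(m+1)/2}\log(1/\varepsilon)$ suffices, and we do not improve on their result.

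The arguments of \cite{Tik,PV,PTV} rest on Talagrand's $L_1-L_2$ bound \cite{Tal-russo} or directly on hypercontractivity. They need a basis in which the quantities $\E|\partial_if(G)|$ are small, and this is why unconditionality enters. The two classical positions control something else, namely the {\it mean Hessian}
\[
\cH(f)=\E\big[f(G)\,(G\otimes G-I)\big],
\]
which equals $\E\nabla^2f(G)$ for smooth $f$ of moderate growth. We show that for convex functions this matrix suffices. Throughout, $|\cdot|$ is the Euclidean (Hilbert--Schmidt) norm of a vector, matrix or tensor, and $P_tf(x)=\E f(e^{-t}x+\sqrt{1-e^{-2t}}\,G)$ is the Ornstein--Uhlenbeck semigroup. Variances are taken with respect to the standard Gaussian measure $\gamma_n$.

\begin{theorem}\label{thm:convex}
Let $f:\R^n\to\R$ be convex. Suppose that, for some $L>0$ and $R\ge1$,
\[
\E|\nabla f(G)|^2\le L^2,\qquad \E\nabla f(G)=0,\qquad |\cH(f)|^2\le L^2/R .
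\]
Then
\begin{align}
\Var(P_tf)&\le \frac{CL^2}{\log(eR)}\,R^{-ct},&&0\le t\le1,\label{eq:short}\\
\Var(P_tf)&\le Ce^{-4t}L^2R^{-1+Ce^{-2t}},&& t\ge0.\label{eq:long}
\end{align}
\end{theorem}

The case $t=0$ is a superconcentration estimate in the sense of Chatterjee \cite{Cha}. The theorem is a counterpart, for convex functions, of the Benjamini--Kalai--Schramm theorem for monotone functions \cite{BKS}; see \cite{Tal-corr,KK} for the related inequalities between Fourier levels and \cite{KMS} for Gaussian versions. The analogy between monotone Boolean functions and symmetric convex sets, with the second Hermite level in the role of the influences, was developed by De, Nadimpalli and Servedio \cite{DNS}. Following an inequality between low levels along the heat flow is in the spirit of Eldan's work \cite{Eld}.

The new ingredient is an inequality between the averaged derivatives of orders two, three and four of a convex function. Put $\Phi=V''$, where $V(e^{-2t})=\Var(P_tf)$. Up to a small error, the inequality gives
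\[
\Phi'\le\tfrac9{10}\sqrt{\Phi\,\Phi''}+C\log(eR)\,\Phi .
\]
Since $\frac9{10}<1$, a solution whose logarithmic derivative is much larger than $\log(eR)$ must blow up in a short time. But $\Phi$ is finite on $[0,1)$.

The inequality is proved in Section \ref{sec:third}, and Theorem \ref{thm:convex} is derived from it in Section \ref{sec:super}. Section \ref{sec:norms} contains the proofs of Theorem \ref{thm:main} and Corollary \ref{cor:dvo}. Section \ref{sec:rem} discusses optimality.

\section{A third-order inequality for convex functions}\label{sec:third}

We write $\langle\cdot,\cdot\rangle$ for the Euclidean inner product of tensors and $\preceq$ for the positive semidefinite order. We need one fact about random matrices \cite[Lemmas 3.4 and 4.3]{Tro}: if $A_1,\dots,A_n$ are symmetric matrices, then
\begin{equation}\label{eq:mgf}
\E\tr\exp\Big(\sum_iG_iA_i\Big)\le\tr\exp\Big(\frac12\sum_iA_i^2\Big).
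\end{equation}

\begin{proposition}\label{prop:third}
Let $g:\R^n\to\R$ be smooth and convex, with bounded derivatives of orders $2,3,4$. Put
\[
H=\nabla^2g(G),\qquad \bar H=\E H,\qquad T=\E\nabla^3g(G),\qquad Q=\E\nabla^4g(G).
\]
Then, for every $u\ge1$,
\begin{equation}\label{eq:third}
|T|^2\le\frac9{10}\,|\bar H|\,|Q|+Cu\,|\bar H|^2+Ce^{-u}\,\E|H|^2 .
\end{equation}
\end{proposition}

\begin{proof}
We use only that $H\succeq0$, that $T$ and $Q$ are symmetric tensors, and the integration by parts formulas
\begin{equation}\label{eq:ibp}
\E[G_iH_{jk}]=T_{ijk},\qquad \E[G_iG_{i'}H_{kk'}]=\delta_{ii'}\bar H_{kk'}+Q_{ii'kk'}.
\end{equation}
Let $T_i=(T_{ijk})_{j,k}$ and $\Sigma=\sum_iT_i^2$. Thus
\begin{equation}\label{eq:Sigma}
\langle\Sigma x,x\rangle=\sum_{i,j}\Big(\sum_kT_{ijk}x_k\Big)^2,\qquad W:=|T|^2=\tr\Sigma .
\end{equation}
We may assume that $W>0$ and, after a rotation, that $\Sigma={\rm diag}(\sigma_j^2)$ with $\sigma_j\ge0$. An index with $\sigma_j=0$ occurs in no nonzero entry of $T$. We discard such indices and restrict $G,H,\bar H,Q$ to the remaining ones. This preserves the properties listed above and can only decrease the right side of \eqref{eq:third}.

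Fix $\epsilon=10^{-2}$ and $\eta=\epsilon^2$. Define the {\it level} $\nu(j)\in\mathbb Z$ of an index by $\eta^{\nu(j)+1}<\sigma_j\le\eta^{\nu(j)}$, and set
\[
S_{ijk}=T_{ijk}\mathbf 1_{\{\nu(k)\ge\max(\nu(i),\nu(j))+2\}},\qquad w=|S|^2,\qquad
w'=\sum_{i,j,k}T_{ijk}^2\mathbf 1_{\{|\nu(j)-\nu(k)|\le1\}}.
\]
Among three levels, either the largest exceeds the other two by at least $2$, or the two largest differ by at most $1$. By the symmetry of $T$,
\begin{equation}\label{eq:split}
W\le3w+3w'.
\end{equation}

\smallskip\noindent{\it Step 1: Comparable levels.}
Let $R_m$ be the coordinate projection onto the indices of level $m$ or $m+1$, and let $r_m$ be its rank. Regard $Y_m=\eta^{-m}\sum_iG_iR_mT_iR_m$ as an operator on the range of $R_m$. By \eqref{eq:ibp},
\[
w'\le\sum_m\sum_i|R_mT_iR_m|^2=\sum_m\eta^m\,\E\langle R_mHR_m,Y_m\rangle .
\]
Since $\sum_i(R_mT_iR_m)^2\preceq R_m\Sigma R_m\preceq\eta^{2m}R_m$, inequality \eqref{eq:mgf} gives $\E\tr e^{vY_m}\le r_me^{v^2/2}$. Take $v=\sqrt{2u}\ge 1$ and let $Z_m$ be the positive part of $Y_m-vR_m$. From $z_+^2\le e^{vz}$ we get
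\[
\E|Z_m|^2\le e^{-v^2}\,\E\tr e^{vY_m}\le r_me^{-u}.
\]
Now $Y_m\preceq vR_m+Z_m$ and $H\succeq0$. Hence
\[
w'\le\sum_m\eta^m\sqrt{r_m}\,\Big(\sqrt{2u}\,|R_m\bar HR_m|+e^{-u/2}\big(\E|R_mHR_m|^2\big)^{1/2}\Big).
\]
Each index is retained by two of the projections. Therefore $\sum_m\eta^{2m}r_m\le2\eta^{-4}W$, and $\sum_m|R_mBR_m|^2\le2|B|^2$ for every matrix $B$. By the Cauchy--Schwarz inequality,
\[
w'\le2\eta^{-2}\sqrt W\,\big(\sqrt{2u}\,|\bar H|+e^{-u/2}(\E|H|^2)^{1/2}\big),
\]
and so
\begin{equation}\label{eq:balanced}
3w'\le\frac W{100}+Cu\,|\bar H|^2+Ce^{-u}\,\E|H|^2.
\end{equation}
If $w\le W/4$, then \eqref{eq:split} and \eqref{eq:balanced} already imply \eqref{eq:third}. From now on we assume that $W\le4w$.

\smallskip\noindent{\it Step 2: Separated levels.}
Consider the matrices $S_j=(S_{ijk})_{i,k}$, with rows indexed by $i$ and columns by $k$. Let $\Gamma=(\langle S_j,S_l\rangle)_{j,l}$ be their Gram matrix, and put
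\[
D=(\Gamma+\epsilon^2\Sigma)^{1/2},\qquad \xi_j=\sum_l(D^{-1/2})_{jl}S_l,\qquad \widehat S_j=\sum_l(D^{-1})_{jl}S_l .
\]
Define the tensor of order four
\begin{equation}\label{eq:Pi}
\Pi:=\sum_j\xi_j\otimes\xi_j=\sum_j\widehat S_j\otimes S_j=\sum_jS_j\otimes\widehat S_j .
\end{equation}
Since $\tr\Gamma=w$ and $D^{-1}\Gamma D^{-1}\preceq I$, we have
\begin{equation}\label{eq:sizes}
|D|^2=w+\epsilon^2W\le(1+4\epsilon^2)w,\qquad |\Pi|^2=\tr(D^{-1}\Gamma D^{-1}\Gamma)\le w .
\end{equation}
By \eqref{eq:ibp},
\[
w=\langle T,S\rangle=\sum_j\E\langle He_j,S_j^\top G\rangle=\sum_j\E\langle HD^{1/2}e_j,\xi_j^\top G\rangle .
\]
Apply the Cauchy--Schwarz inequality for the positive semidefinite form $H$, and then the second formula in \eqref{eq:ibp}. This gives
\begin{equation}\label{eq:CS}
w^2\le\langle\bar H,D\rangle\sum_j\E\langle H\xi_j^\top G,\xi_j^\top G\rangle
=\langle\bar H,D\rangle\Big(\Big\langle\bar H,\sum_j\xi_j^\top\xi_j\Big\rangle+\langle Q,\Pi\rangle\Big).
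\end{equation}
Two claims control the last factor.

\smallskip\noindent{\it Claim 1.} For every vector $x$ we have $\sum_j|\widehat S_jx|^2\le2\epsilon^2|x|^2$.

\smallskip\noindent{\it Proof of Claim 1.} Since $D^{-2}\preceq\epsilon^{-2}\Sigma^{-1}$,
\[
\sum_j|\widehat S_jx|^2\le\epsilon^{-2}\sum_{i,j}\sigma_j^{-2}\Big(\sum_kS_{ijk}x_k\Big)^2 .
\]
Group the pairs $(i,j)$ according to $m=\max(\nu(i),\nu(j))$. In the $m$-th group, $\sigma_j>\eta^{m+1}$ and $\sum_kS_{ijk}x_k=\sum_kT_{ijk}x^{(m)}_k$, where $x^{(m)}$ is the restriction of $x$ to the levels $\ge m+2$. By \eqref{eq:Sigma}, the right side is at most
\[
\epsilon^{-2}\sum_m\eta^{-2m-2}\langle\Sigma x^{(m)},x^{(m)}\rangle
=\epsilon^{-2}\sum_kx_k^2\sigma_k^2\sum_{m\le\nu(k)-2}\eta^{-2m-2}
\le\frac{\epsilon^{-2}\eta^2}{1-\eta^2}\,|x|^2\le2\epsilon^2|x|^2 .
\]
This proves Claim 1.

\smallskip
Claim 1 says that the matrix obtained by stacking the $\widehat S_j$ vertically has operator norm at most $\sqrt2\,\epsilon$. Using \eqref{eq:Pi}, we deduce that
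\begin{equation}\label{eq:partialtrace}
\Big|\sum_j\xi_j^\top\xi_j\Big|=\Big|\sum_j\widehat S_j^\top S_j\Big|\le\sqrt2\,\epsilon\sqrt w .
\end{equation}
Let $\Sym\Pi=\frac1{24}\sum_\pi\Pi^\pi$ be the average of $\Pi$ over all permutations of its four indices.

\smallskip\noindent{\it Claim 2.} We have $|\Sym\Pi|^2\le\big(\frac1{12}+\frac43\epsilon^2\big)w$.

\smallskip\noindent{\it Proof of Claim 2.} Note that $|\Sym\Pi|^2=\frac1{24}\sum_\pi\langle\Pi,\Pi^\pi\rangle$. The $(i,k)$ entry of each $\xi_j$ vanishes unless $\nu(k)>\nu(i)$. Consequently
\begin{equation}\label{eq:triangular}
\langle\xi_j,\xi_l^\top\rangle=0,\qquad\tr(\xi_j\xi_l\xi_j\xi_l)=0\qquad\text{for all }j,l.
\end{equation}
Eight permutations preserve the partition $\{1,2\},\{3,4\}$. Two of them fix $\Pi$, and each of these contributes $|\Pi|^2\le w$. The other six transpose at least one factor of $\xi_l\otimes\xi_l$, and they contribute $0$ by \eqref{eq:triangular}.

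For each of the remaining sixteen permutations,
\[
\langle\Pi,\Pi^\pi\rangle=\sum_{j,l}\tr\big(\xi_j^{\circ}\,\xi_l^{\circ}\,\xi_j^{\circ}\,\xi_l^{\circ}\big),
\]
where each $\circ$ stands either for a transposition or for nothing, in a pattern depending only on $\pi$. If all four factors are of the same kind, the sum vanishes by \eqref{eq:triangular}. Otherwise some transposed factor is followed, cyclically, by an untransposed one. Rotate the product so that it starts with the latter, and exchange the names $j,l$ if necessary. Applying \eqref{eq:Pi} to the sum over $j$ and to the sum over $l$, we obtain
\[
\langle\Pi,\Pi^\pi\rangle=\sum_{j,l}\tr\big(\xi_j\,\xi_l^\circ\,\xi_j^\circ\,\xi_l^\top\big)
=\sum_{j,l}\big\langle\widehat S_jS_l^\circ,\ \widehat S_l(S_j^\circ)^\top\big\rangle .
\]
Claim 1, applied column by column, gives $\sum_{j,l}|\widehat S_jS_l^\circ|^2\le2\epsilon^2w$, and the same bound holds for the second family. So each of the sixteen terms is at most $2\epsilon^2w$. This proves Claim 2.

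\smallskip
As $Q$ is symmetric, $\langle Q,\Pi\rangle\le|Q|\,|\Sym\Pi|$. Insert this, \eqref{eq:sizes}, \eqref{eq:partialtrace} and Claim 2 into \eqref{eq:CS}, and divide by $w/3$. The result is
\[
3w\le\sqrt{1+4\epsilon^2}\,\Big(3\sqrt2\,\epsilon\,|\bar H|^2+\sqrt{\tfrac34+12\epsilon^2}\;|\bar H|\,|Q|\Big)\le|\bar H|^2+0.87\,|\bar H|\,|Q| .
\]
Together with \eqref{eq:split} and \eqref{eq:balanced} this yields \eqref{eq:third}, because $0.87/0.99<9/10$.
\end{proof}

\section{Superconcentration from the mean Hessian}\label{sec:super}

For $f\in L_2(\gamma_n)$ let $f=\sum_{d\ge0}f_d$ be the Hermite decomposition, and put
\[
V(s)=\sum_{d\ge1}s^d\,\|f_d\|_{L_2}^2,\qquad0\le s\le1 .
\]
Recall the standard identities
\[
V(e^{-2t})=\Var(P_tf),\quad V'(0)=|\E\nabla f(G)|^2,\quad V'(1)=\E|\nabla f(G)|^2,\quad V''(0)=|\cH(f)|^2 .
\]

\begin{lemma}\label{lem:ode}
Let $f\in L_2(\gamma_n)$ be convex. For $0\le s\le1/4$ and $u\ge1$,
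\begin{equation}\label{eq:ode}
V'''(s)\le\frac9{10}\sqrt{V''(s)\,V^{(4)}(s)}+C_0u\,V''(s)+C_0e^{-u}\,V''(1/2).
\end{equation}
\end{lemma}

\begin{proof}
All terms of \eqref{eq:ode} are continuous in $f\in L_2(\gamma_n)$. Also, $f$ is the $L_2$-limit of an increasing sequence of maxima of finitely many affine functions. So we may assume that $f$ is Lipschitz.

For $0\le s<1$, the function $F_s(x)=\E f(x+\sqrt{1-s}\,G)$ is then smooth and convex, with bounded derivatives of every positive order. We have $P_tf(x)=F_s(\sqrt s\,x)$ when $s=e^{-2t}$. Combining this with the identity $\E|\nabla^m\phi(G)|^2=\sum_dd(d-1)\cdots(d-m+1)\|\phi_d\|_{L_2}^2$, we get
\[
V^{(m)}(s)=\E|\nabla^mF_s(\sqrt s\,G)|^2,\qquad m\ge1 .
\]
Fix $s\le1/4$. For $y\in\R^n$, apply Proposition \ref{prop:third} to $g_y(x)=F_{s+1/4}(y+x/2)$, noting that $\E\nabla^mg_y(G)=2^{-m}\nabla^mF_s(y)$. Now average over $y=\sqrt s\,G'$, where $G'$ is an independent copy of $G$, and use the Cauchy--Schwarz inequality on the first term on the right. Since $\E|\nabla^2g_y(G)|^2$ averages to $2^{-4}V''(s+1/4)\le2^{-4}V''(1/2)$, we obtain \eqref{eq:ode}.
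\end{proof}

\begin{proposition}\label{prop:growth}
Under the assumptions of Theorem \ref{thm:convex}, with $L=1$,
\[
V''(s)\le\frac2R\,(eR)^{C_1s},\qquad0\le s\le1/8 .
\]
\end{proposition}

\begin{proof}
Since $(d-1)2^{2-d}\le1$, we have $V''(1/2)\le V'(1)\le1$. Take $u=\log(eR)$, $\Psi=V''+e^{-u}$ and $y=\Psi'/\Psi$. The function $y$ is smooth on $[0,1)$, and $\Psi''/\Psi=y'+y^2$. By Lemma \ref{lem:ode},
\[
y\le\frac9{10}\sqrt{y'+y^2}+C_0u\qquad\text{on }[0,1/4].
\]
Let $C_1=\max\{20C_0,80\}$. At every point of $[0,1/4]$ where $y\ge C_1u$, we get
\[
y'\ge\big((19/18)^2-1\big)y^2\ge y^2/10.
\]
Suppose that $y(s_1)>C_1u$ for some $s_1\le1/8$. Then $y$ increases on $[s_1,1/4]$ and $(1/y)'\le-1/10$ there. Hence
\[
0<\frac1{y(1/4)}\le\frac1{y(s_1)}-\frac1{80}<0,
\]
which is impossible. Thus $y\le C_1u$ on $[0,1/8]$. It remains to integrate and to note that $\Psi(0)\le2/R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
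We may assume that $L=1$. Write $s=e^{-2t}$, and recall that $V(0)=V'(0)=0$.

For $s\le1/8$, estimate \eqref{eq:long} follows from $V(s)\le s^2V''(s)/2$ and Proposition \ref{prop:growth}. For $s>1/8$ it follows from $V(s)\le s^2$, provided that the constant in the exponent is at least $8$.

For \eqref{eq:short} we use log-convexity, as in \cite{Cha}. Put $s_0=1/(2C_1)$. By Proposition \ref{prop:growth},
\[
V'(s_0)\le s_0V''(s_0)\le R^{-1/2},
\]
while $V'(1)\le1$. The power series $V'$ has nonnegative coefficients, so H\"older's inequality gives $V'(s_0^\theta)\le R^{-\theta/2}$ for $0\le\theta\le1$. Together with the monotonicity of $V'$, this shows that $V'(r)\le R^{-c(1-r)}$ for all $r\in[0,1]$. Therefore
\[
V(s)\le\int_0^sR^{-c(1-r)}\,dr\le\frac{C}{\log(eR)}\,R^{-c(1-s)} .
\]
Finally, $1-s\ge t/2$ when $0\le t\le1$.
\end{proof}

\section{Concentration in the classical positions and Dvoretzky's theorem}\label{sec:norms}

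In this section $f(x)=\|x\|$ and $M=\E f(G)$. We have $2/\pi\le k\le n$, and the Poincar\'e inequality gives $\E f(G)^2\le M^2+b^2\le3M^2$. Theorem \ref{thm:convex} will be applied to the truncations
\[
h_r=(f-r)_+,\qquad r\ge0 .
\]
These functions are convex and even, so $\E\nabla h_r(G)=0$. Moreover $\E|\nabla h_r(G)|^2\le b^2\,\Pp(f(G)>r)$.

\begin{lemma}\label{lem:hessian}
For every norm and every $r\ge0$,
\begin{equation}\label{eq:mono}
0\preceq\cH(h_r)\preceq\cH(f)\preceq\cH(h_r)+r\,\Pp(f(G)\le r)\,I .
\end{equation}
If the norm is in the $\ell$-position or in the position of minimal $M$, then
\begin{equation}\label{eq:iso}
\cH(h_r)\preceq\frac{3M^2}{rn}\,I,\qquad0<r\le M .
\end{equation}
\end{lemma}

\begin{proof}
Let $J(s)=\cH(\mathbf 1_{\{f>s\}})=\E[\mathbf 1_{\{f(G)\le s\}}(I-G\otimes G)]$. Clearly $J(s)\preceq\Pp(f(G)\le s)I$. We also have $J(s)\succeq0$; this is the positivity of the convex influences in \cite{DNS}. Indeed, for a unit vector $\theta$, the function $x\mapsto\Pp(f(G)\le s\mid\langle G,\theta\rangle=x)$ is even and log-concave, hence nonincreasing in $|x|$. Its covariance with $x^2$ under $\gamma_1$ is therefore nonpositive. By Fubini's theorem,
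\[
\cH(h_r)=\int_r^\infty J(s)\,ds,\qquad\cH(f^2)=\int_0^\infty2sJ(s)\,ds .
\]
This proves \eqref{eq:mono}, and it also shows that $2r\,\cH(h_r)\preceq\cH(f^2)$.

Let $q\in\{1,2\}$ and let $A$ be a symmetric matrix. Differentiating the Gaussian density, we see that the derivative of $\tau\mapsto\E f(e^{\tau A}G)^q$ at $0$ is $\langle\cH(f^q),A\rangle$. For $A=I$ this derivative equals $q\,\E f(G)^q$. In the position which minimizes the $q$-th moment, it vanishes whenever $\tr A=0$. Thus $\cH(f)=(M/n)I$ in the position of minimal $M$, and $\cH(f^2)=(2\E f(G)^2/n)I$ in the $\ell$-position. Each of these identities implies \eqref{eq:iso}.
\end{proof}

The next lemma converts variance bounds for $P_th_r$ into lower deviation estimates for $f$. For $r=t=0$ it is the variance-sensitive inequality of \cite{PV-sdi}, in the case of norms. The idea of combining that inequality with the semigroup is from \cite{PTV}.

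\begin{lemma}\label{lem:lower}
Let $f$ be any norm and let $r,t\ge0$. Put $\rho=e^{-t}$ and $M_r=\E[f(G)\mathbf 1_{\{f(G)>r\}}]$. For $x\le\rho M_r$,
\[
\Pp(f(G)\le x)\le\exp\Big(-\frac{\rho^2(\rho M_r-x)^2}{2\Var(P_th_r)}\Big).
\]
\end{lemma}

\begin{proof}
Let $(B_s)$ be a standard Brownian motion in $\R^n$ with filtration $(\mathcal F_s)$. The variational formula of Bou\'e--Dupuis and Borell \cite{BD,Bor} states that, for bounded continuous $\varphi$,
\begin{equation}\label{eq:BD}
-\log\E e^{-\varphi(B_1)}=\inf_a\E\Big[\varphi\Big(B_1+\int_0^1a_s\,ds\Big)+\frac12\int_0^1|a_s|^2\,ds\Big],
\end{equation}
where $a$ ranges over the progressively measurable processes with $\E\int_0^1|a_s|^2ds<\infty$. The formula extends to $\varphi=\lambda f$, $\lambda\ge0$. To see this, apply it to $\min\{\lambda f,N\}$. Nearly optimal processes have energy bounded uniformly in $N$, so the truncation error tends to $0$ as $N\to\infty$.

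The gradient $\nabla h_r=\mathbf 1_{\{f>r\}}\nabla f$ lies in the dual unit ball almost everywhere, and hence so does $z=P_t(\nabla h_r)$. By the symmetry of $P_t$ and Euler's identity,
\[
\E\langle z(G),G\rangle=\rho\,\E\langle\nabla h_r(G),G\rangle=\rho M_r .
\]
Put $z_s=\E[z(B_1)\mid\mathcal F_s]$. Since $\nabla P_th_r=\rho z$, the Clark--Ocone formula gives
\[
\Var(P_th_r)=\rho^2\int_0^1\E|z_s|^2\,ds.
\]
Now use $f(y)\ge\langle z(B_1),y\rangle$ in \eqref{eq:BD}:
\[
-\log\E e^{-\lambda f(G)}\ge\lambda\rho M_r+\inf_a\int_0^1\E\Big[\lambda\langle z_s,a_s\rangle+\frac12|a_s|^2\Big]ds
\ge\lambda\rho M_r-\frac{\lambda^2}{2\rho^2}\Var(P_th_r).
\]
The lemma follows from Markov's inequality with $\lambda=\rho^2(\rho M_r-x)/\Var(P_th_r)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We begin with (iii), which is needed for the other two parts in the $\ell$-position.

\smallskip\noindent(iii). Take $r=M/2$, so that $M_r\ge M/2$. By Lemma \ref{lem:hessian} we have $|\cH(h_r)|^2\le36M^2/n$. Also $b^2\le2M^2$. So Theorem \ref{thm:convex} applies to $h_r$ with $L=6M$ and $R=n$. For $\delta\le1/4$ choose $\rho=e^{-t}=4\delta$. Then $\rho M_r-\delta M\ge\delta M$, and \eqref{eq:long} gives
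\[
\Var(P_th_r)\le C\delta^4M^2n^{-1+C\delta^2}.
\]
Lemma \ref{lem:lower} with $x=\delta M$ now yields (iii). For $1/4<\delta\le1/2$ we may take $C\ge16$ in (iii), and the assertion follows from \eqref{eq:classical}.

\smallskip
By (iii), there is a universal $\delta_0\in(0,1/2]$ such that $\Pp(f(G)\le\delta_0M)\le e^{-c\sqrt n}$. Lemma \ref{lem:hessian} with $r=\delta_0M$ then shows that $\cH(f)\preceq(CM/n)I$. Set $R=n/k$. By \eqref{eq:mono}, for some $C_2\ge1$,
\begin{equation}\label{eq:allr}
|\cH(h_r)|^2\le C_2M^2/n=C_2b^2/R\qquad\text{for all }r\ge0 .
\end{equation}
In particular, \eqref{eq:short} applied to $h_0=f$ gives
\begin{equation}\label{eq:varf}
\Var(P_tf)\le\frac{Cb^2}{\log(eR)}\,R^{-ct},\qquad0\le t\le1 .
\end{equation}

\smallskip\noindent(i). Let $\mu$ be the median of $f(G)$ and let $p(r)=\Pp(f(G)>r)$. Suppose that $r\ge\mu$ and $p(r)\ge R^{-1/2}$. By \eqref{eq:allr}, Theorem \ref{thm:convex} applies to $h_r$ with $L^2=C_2b^2p(r)$ and with $\sqrt R$ in place of $R$. Since $p(r)\le1/2$, we have $(\E h_r(G))^2\le\frac12\E h_r(G)^2$. Thus, for every $\tau>0$,
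\[
\tau^2p(r+\tau)\le\E h_r(G)^2\le2\Var(h_r)\le\frac{Cb^2}{\log(eR)}\,p(r).
\]
Choose $\tau=C_3b/\sqrt{\log(eR)}$, with $C_3\ge3$ so large that this reads $p(r+\tau)\le p(r)/e$. By induction,
\[
p(\mu+j\tau)\le\max\{e^{-j},R^{-1/2}\},\qquad j=0,1,2,\dots
\]
If $j\le\frac12\log R$, the maximum is $e^{-j}$. If $j>\frac12\log R$, then $3j\ge\log(eR)$, and Gaussian concentration about the median gives
\[
p(\mu+j\tau)\le e^{-j^2\tau^2/(2b^2)}\le e^{-j}.
\]
By \eqref{eq:varf} we have $|\mu-M|\le\sqrt{\Var(f)}\le C\tau$. Hence $\Pp(f(G)>M+x)\le Ce^{-x/\tau}$ for all $x>0$. In the other direction, Lemma \ref{lem:lower} with $r=t=0$ and \eqref{eq:varf} give $\Pp(f(G)\le M-x)\le e^{-cx^2/\tau^2}$. Since $M/\tau=C_3^{-1}\sqrt{k\log(en/k)}$, these two bounds and \eqref{eq:classical} prove the displayed inequality in (i).

We have $f(x)\ge b|\langle x,\theta\rangle|$ for some unit vector $\theta$, so $\Pp(f(G)>2M)\ge ce^{-4k}$. Comparing with the upper tail just proved, as in \cite{PV}, we find that $\log(en/k)\le Ck$. Therefore $k\ge c\log n$. Considering the cases $k\le\sqrt n$ and $k>\sqrt n$ separately, we get $k\log(en/k)\ge c(\log n)^2$. Thus \eqref{eq:PV} holds with $U=I$.

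\smallskip\noindent(ii). Apply Lemma \ref{lem:lower} with $r=0$, $t=\varepsilon/2$ and $x=(1-\varepsilon)M$. Then $\rho\ge3/4$ and $\rho M-x\ge\varepsilon M/2$. By \eqref{eq:varf},
\[
\Pp\big(f(G)\le(1-\varepsilon)M\big)\le\exp\Big(-c\,\varepsilon^2k\log(en/k)\,(n/k)^{c\varepsilon}\Big).
\]
If $k\le\sqrt n$, then $(n/k)^{c\varepsilon}\ge n^{c\varepsilon/2}$. If $k>\sqrt n$, then $k\ge c\,n^{1/4}(\log n)^2$. In both cases the right side is at most $\exp(-c(\varepsilon\log n)^2n^{c\varepsilon})$. This proves (ii) for $\varepsilon\ge1/\log n$. For smaller $\varepsilon$, (ii) is trivial once $C$ is large enough.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dvo}]
Let $A$ be an $n\times m$ standard Gaussian matrix. Its range is Haar distributed. Take an $\varepsilon/20$-net of $S^{m-1}$ with at most $(60/\varepsilon)^m$ points. Apply Theorem \ref{thm:main}(i) at each point of the net, both to $\|\cdot\|$ and to the Euclidean norm, which is in both positions. Outside an event of probability at most $C(60/\varepsilon)^mn^{-c\varepsilon}$, the ratios $\|A\theta\|/M$ and $|A\theta|/\E|G|$ lie within $\varepsilon/20$ of $1$ on the net. By the triangle inequality, they then lie within $\varepsilon/8$ of $1$ on all of $S^{m-1}$. Since $\big(\frac{1+\varepsilon/8}{1-\varepsilon/8}\big)^2\le1+\varepsilon$, the range of $A$ is $(1+\varepsilon)$-spherical. The stated probability follows on adjusting the constants.
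\end{proof}

\section{Further remarks and questions}\label{sec:rem}

\noindent{\bf \S\,1. Optimality.} The cube is in both classical positions. It shows that (i) and (ii) cannot be improved beyond the constants \cite{Sch}, and likewise (iii) for $\delta\ge1/\sqrt{\log n}$ \cite{KV}. For (iii), a change of position does not help either.

\begin{proposition}
Let $U\in GL(n)$ and $M=\E\|UG\|_\infty$. If $C/\sqrt{\log n}\le\delta\le1/2$, then
\[
\Pp(\|UG\|_\infty\le\delta M)\ge\exp(-Cn^{1-c\delta^2}).
\]
\end{proposition}

\begin{proof}
Order the rows $u_1,\dots,u_n$ of $U$ so that $u_{j+1}$ is a row farthest from $E_j={\rm span}\{u_1,\dots,u_j\}$. Let $m=\lceil\sqrt n\rceil$ and $\sigma=\max_i{\rm dist}(u_i,E_m)$. The vectors $u_1,\dots,u_m$ are $\sigma$-separated, so Sudakov's inequality gives $M\ge c\sigma\sqrt{\log n}$.

Write $G=G'+G''$, where $G'$ is the orthogonal projection of $G$ onto $E_m$. Then $\E\|UG'\|_\infty\le M$, and so $\Pp(\|UG'\|_\infty\le2M)\ge1/2$. By scaling in $E_m$,
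\[
\Pp(\|UG'\|_\infty\le\delta M/2)\ge\tfrac12(\delta/4)^m\ge\exp(-Cn^{3/4}).
\]
The coordinates of $UG''$ have variance at most $\sigma^2$. By \v Sid\'ak's inequality \cite{Sid},
\[
\Pp(\|UG''\|_\infty\le\delta M/2)\ge(1-n^{-c\delta^2})^n\ge\exp(-2n^{1-c\delta^2}).
\]
Since $G'$ and $G''$ are independent, the two bounds may be multiplied.
\end{proof}

\medskip\noindent{\bf \S\,2. The normalized variance.} By \eqref{eq:varf}, every norm in either classical position satisfies
\[
\frac{\Var\|G\|}{(\E\|G\|)^2}\le\frac{C}{k\log(en/k)}\le\frac{C'}{(\log n)^2}.
\]
In \cite{PV} the first inequality was obtained for $1$-unconditional norms.

\medskip\noindent{\bf \S\,3. Level inequalities.} Let $f$ be as in Theorem \ref{thm:convex}, with $L=1$, and let $3\le d\le2+\frac18C_1\log(eR)$. Taking $s=(d-2)/(C_1\log(eR))$ in Proposition \ref{prop:growth} gives
\[
d(d-1)\,\|f_d\|_{L_2}^2\le\frac2R\Big(\frac{eC_1\log(eR)}{d-2}\Big)^{d-2}.
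\]
This has the same form as the inequalities of Talagrand \cite{Tal-corr} and of Keller and Kindler \cite{KK} for monotone Boolean functions, with the second level in place of the first.

\medskip\noindent{\bf \S\,4. Sharp constants.} Our method does not identify the best constants in the exponents. For fixed $\delta\in(0,1)$, the cube satisfies $\Pp(\|G\|_\infty\le\delta\,\E\|G\|_\infty)=\exp(-n^{1-\delta^2+o(1)})$. We do not know whether every norm in the $\ell$-position satisfies the corresponding upper bound.

\end{document}
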